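\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sh}{\mathsf{T}}
\newcommand{\cur}{\mathsf{j}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Md}{\mathcal{M}_d(\mathbb{C})}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}

\title[Energy diffusion in quantum spin chains]{Tensor embeddings at fixed dimension:\\ energy diffusion in quantum spin chains}
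\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sums of GUE matrices embedded on overlapping tensor legs describe the limits in the tensor free central limit theorem. They are also a standard model of generic many-body Hamiltonians, whose energy is expected to diffuse. We prove diffusive scaling for such a model with infinitely many legs of a \emph{fixed} dimension $d\geq2$. Take any translation invariant, finite range spin chain, and add an arbitrarily small multiple of a translation invariant GUE interaction which decays faster than every power. Almost surely, the mean square displacement of the energy at infinite temperature is $t^{1+o(1)}$, an energy wave of wave number $k$ relaxes in time $|k|^{-2+o(1)}$, and all local observables thermalize in time average. The system is closed, its Hamiltonian does not depend on time, and no weak coupling or large dimension limit is taken. The main tool is an estimate showing that Wick contractions between distinct times vanish. It is proved with a monotone observable built from the momenta conjugate to one of the GUE matrices.
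\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Random matrices were introduced in physics as models of complicated Hamiltonians. The Hamiltonian of an extended system has more structure than a single random matrix: it acts on a tensor product, and each of its terms involves only some of the legs. This structure is what makes transport possible. For a generic Hamiltonian, energy is expected to spread diffusively, over a distance $\sqrt t$ in time $t$. Deriving this behavior from reversible dynamics is an old problem of mathematical physics; see the survey \cite{BLR00}.

Non-commutative probability describes such models when the dimension $d$ of the legs is large. Independent invariant matrices placed on subsets of the legs are asymptotically $\eps$-free \cite{ML19,CC21}. Nechita and Park \cite{NP25} introduced the notion of \emph{tensor freeness}. They showed that copies of a single invariant matrix embedded on different legs are asymptotically tensor free \cite[Section 8.2]{NP25}, and that the limits in their central limit theorem are limits of sums of embedded GUE matrices \cite[Section 9]{NP25}. These results concern moments of fixed order, for a fixed number of legs, as $d\to\infty$. A spin chain is in the opposite regime, where $d$ is fixed while the number of legs and the time are unbounded.

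Energy conserving dynamics was a stated motivation of Morampudi and Laumann \cite{ML19}. Pollock et al.\ \cite{PKPIR25,PKRI25} studied energy transport in chains of local random matrices by free probability and numerics. Chalker and Hahn \cite{CH25} obtained a classical master equation for a GUE chain in the limit of large $d$ and weak coupling, and observed its diffusive behavior numerically. Rigorous results on energy diffusion have been obtained in the presence of noise \cite{BO11} or of a chaotic external force \cite{CLO23}. For closed quantum chains, there are lower bounds on diffusion constants coming from conserved charges \cite{Pro14,Doy22}. The \emph{spin} transport exponents of the XXZ chain have recently been determined using integrability (see \cite{Tak26} and the references there); the energy of that chain moves ballistically. In strongly disordered chains, heat conduction is slower than diffusive \cite{DGHP24}.

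This paper makes two contributions.
\begin{itemize}
\item On the side of \emph{random matrices}, we find a substitute for asymptotic tensor freeness which holds at fixed $d$ and for long times. The large dimension is supplied by long intervals of legs; see Table~\ref{tab}.
\item On the side of \emph{dynamics}, we show that every translation invariant chain of finite range, integrable or not, acquires diffusive scaling under an arbitrarily small, static and translation invariant GUE perturbation.
\end{itemize}

\begin{table}[htb]
\begin{tabular}{|c|c|c|}
\hline
Large $d$, fixed number of legs & Fixed $d$, infinitely many legs & Reference\\ \hline
different embeddings do not contract & the same holds for long intervals & Lemma~\ref{lem:short}\\ \hline
moments of fixed order & contractions between distinct times & Theorem~\ref{thm:noreturn}\\ \hline
semicircular elements & outgoing and incoming observables & Proposition~\ref{prop:out}\\ \hline
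\end{tabular}
\caption{Features of the large dimension theory and their counterparts here.}\label{tab}
\end{table}

We now define the model. Fix $d\geq2$, $\eps>0$, and Hermitian matrices $\Psi_n\in\Md^{\otimes n}$, $n\geq1$, of which only finitely many are non-zero. Let $G_n\in\Md^{\otimes n}$ be independent GUE matrices with $\E\tr G_n^2=1$, where $\tr$ is the normalized trace. Put
\begin{equation}\label{eq:model}
\Phi_n:=\Psi_n+\eps J_nG_n,\qquad J_s:=\exp\big(-(\log s)^{3/2}\big)\quad(s\geq1),\qquad H:=\sum_I\Phi_I .
\end{equation}
The formal sum runs over the finite intervals $I\subset\Z$, and $\Phi_I$ is the matrix $\Phi_{|I|}$ embedded on the legs $I$. The \emph{same} matrix is used on all intervals of a given length, so every realization of $H$ is translation invariant. Let $\Theta_t$ be the Heisenberg evolution of the infinite chain. The energy density, its correlation function and its structure factor are
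$$h_x:=\sum_{I\ni x}\frac{\Phi_I-\tr\Phi_I}{|I|},\qquad \Cc(x,t):=\tr\big(h_0\,\Theta_t(h_x)\big),\qquad S(k,t):=\sum_{x\in\Z}\cos(kx)\,\Cc(x,t).$$
We write $\|a\|_2^2=\tr(a^*a)$.

\begin{theorem}[Energy diffusion]\label{thm:main}
Let $\Xi(t):=\exp(10(\log t)^{3/4})=t^{o(1)}$. For every $d\geq2$, every finite range interaction $\Psi$ and every $\eps>0$, almost surely, the following holds for all sufficiently large $t$.
\begin{enumerate}
\item The mean square displacement satisfies
$$\frac{t}{\Xi(t)}\leq\sum_{x\in\Z}x^2\,\Cc(x,t)\leq t\,\Xi(t).$$
\item For all $0<|k|\leq\pi$,
$$S(k,0)-S(k,t)\leq k^2t\,\Xi(t),\qquad \frac1{t^2}\int_0^t\!\!\int_0^tS(k,s-s')\,ds\,ds'\leq\frac{\Xi(t)}{k^2t}.$$
If $k^2t\leq1/\Xi(t)$, then also $S(k,0)-S(k,t)\geq k^2t/\Xi(t)$.
\item For every local observable $a$, with a threshold on $t$ depending on $a$,
$$\Big\|\frac1t\int_0^t\Theta_s(a)\,ds-\tr a\Big\|_2^2\leq\frac{\Xi(t)}{\sqrt t}.$$
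This also holds for $a=h_0$, and then the left-hand side is at least $1/(\Xi(t)\sqrt t)$.
\end{enumerate}
\end{theorem}

Thus the dynamical exponent is $2$. Part (1) is equivalent to two-sided bounds on the finite time Green--Kubo integral, see \eqref{eq:GK}; in particular the energy Drude weight vanishes. Since $\Psi$ and $\eps$ are arbitrary, the interactions satisfying (1)--(3) are dense in the Fr\'echet space of translation invariant interactions defined by the norms $\sup_nn^q\|\Phi_n\|_\infty$, $q\geq0$. We are not aware of an earlier proof of such a density statement.

The second result is the probabilistic input. We state a simple case here.

\begin{theorem}[Case of Theorem~\ref{thm:noreturn}, vanishing of contractions]\label{thm:intro2}
Let $T$ be a large integer, and let $H_L$ be the sum of the terms of $H$ contained in $(-L,L]$, where $L=T^3$. Let $I,I'\subset(-L,L]$ be intervals of the same length $n\in[e^{2\sqrt{\log T}},T]$, and let $G'$ be a copy of $G_n$ independent of $H$. Then, with $c>0$ depending only on $d,\Psi,\eps$,
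$$\E\,\big\|\E_{G'}\big[e^{itH_L}G'_Ie^{-itH_L}G'_{I'}\big]\big\|_2^2\leq e^{-c\log^2T},\qquad1\leq|t|\leq T.$$
\end{theorem}

In this sense, a static GUE term on a long interval acts like a noise. Gaussian integration by parts then produces \emph{outgoing} observables, which are uncorrelated with their own future, and \emph{incoming} ones, which have the same property in the past. We show that the energy current and all gradients are short sums of such observables. The decomposition of the current bounds the transport from above, and that of the gradient of the energy bounds it from below.

Several ideas are borrowed. The commutator identity \eqref{eq:comm} is a finite dimensional form of Voiculescu's dual systems \cite{Voi98}. The use of positive commutators goes back to Putnam and Kato \cite{Kat68}, and the words outgoing and incoming are from Lax and Phillips \cite{LP67}. Time integrated commutators such as \eqref{eq:diff} appear in the stability condition of \cite{HKT74}. Decomposing a current into terms with controlled fluctuations is the strategy of Varadhan's method for stochastic dynamics \cite{Var93}.

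Our results are restricted to infinite temperature and to the exponents. We do not prove that a diffusion constant exists, and the proof needs GUE terms of all lengths.

The paper is organized as follows. Section~\ref{sec:background} collects background material. Section~\ref{sec:contractions} proves the vanishing of contractions, and Section~\ref{sec:out} constructs the outgoing and incoming observables. Section~\ref{sec:decomp} contains the decomposition, from which Theorem~\ref{thm:main} is deduced in Section~\ref{sec:diffusion}.

\section{Background on random matrices and quantum spin chains}\label{sec:background}

The letters $C,c$ denote positive constants which may change from line to line. In Sections~\ref{sec:contractions} and \ref{sec:out} they depend only on $d,\Psi,\eps$. In statements about a fixed realization of $(G_n)$, they may also depend on that realization.

\subsection{Observables and Weyl strings}

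Let $\A$ be the $C^*$-algebra $\bigotimes_{\Z}\Md$, with inner product $\la a,b\ra=\tr(a^*b)$ and translations $\sh_x$. The symbol $\|\cdot\|_*$ stands for either $\|\cdot\|_2$ or the operator norm $\|\cdot\|_\infty$. We put $\Lambda_r:=\Z\cap(-r,r]$ and let $\A_r$ be the algebra of observables supported on $\Lambda_r$. For $P\in\Md^{\otimes n}$, we denote by $P_x$ its embedding on $[x+1,x+n]$.

An observable is \emph{almost local} if its distance to $\A_r$ decays faster than every power of $r$. For traceless almost local $a,b$ and $k\in[-\pi,\pi]$, set
$$\la a,b\ra_{(k)}:=\sum_{x\in\Z}e^{ikx}\la a,\sh_xb\ra .$$
This form is positive semidefinite, and its seminorm satisfies
\begin{equation}\label{eq:knorm}
\la a,\sh_1b\ra_{(k)}=e^{-ik}\la a,b\ra_{(k)},\qquad\|a\|_2^2=\int_{-\pi}^\pi\|a\|_{(k)}^2\frac{dk}{2\pi},\qquad\|a\|_{(k)}\leq2\sqrt r\,\|a\|_2\ \ (a\in\A_r).
\end{equation}

A \emph{Weyl string} is a finite tensor product of the $d^2$ Weyl (generalized Pauli) unitaries, possibly multiplied by a phase. Products and adjoints of Weyl strings are Weyl strings, and any two of them commute up to a phase. Conjugation by a Weyl string preserves supports. We write $\Av_P$ for the average over the $d^{2n}$ Weyl strings in $\Md^{\otimes n}$, and define the \emph{contraction}
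$$\omega^{(n)}_{x,y}(a):=\Av_P\,P_x^*\,a\,P_y .$$
The maps $a\mapsto P_x^*aP_y$ form a finite group of isometries for both norms. Hence $\omega^{(n)}_{x,y}$ is an orthogonal projection, and $\|\omega^{(n)}_{x,y}(a)\|_*$ is at most the norm of the average over any subgroup. For $x=y$ it is the normalized partial trace over $[x+1,x+n]$.

\subsection{Gaussian calculus}

Write $G_n=d^{-n}\sum_\alpha\gamma_\alpha E_\alpha$, where $(E_\alpha)$ is a Hermitian orthonormal basis of $\Md^{\otimes n}$ and the $\gamma_\alpha$ are independent standard Gaussian variables. Since $\sum_\alpha E_\alpha\otimes E_\alpha=\sum_PP^*\otimes P$, we have $\E[G_{n,x}\,a\,G_{n,y}]=\omega^{(n)}_{x,y}(a)$ for deterministic $a$. Let $\partial_P$ be the derivative with respect to $G_n$ in the direction $P$, extended complex linearly in $P$. We use the following standard facts \cite{AGZ10,Jan97}.

If $F(P;G_n)$ is linear in $P$, and smooth in $G_n$ with polynomially bounded derivatives, then
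\begin{equation}\label{eq:ibp}
\E\,F(G_n;G_n)=\E\,\Av_P\,\partial_{P^*}F(P;G_n).
\end{equation}
The Poincar\'e inequality reads
\begin{equation}\label{eq:poincare}
\operatorname{Var}F(G_n)\leq d^{-2n}\,\E\sum_\alpha|\partial_{E_\alpha}F|^2 .
\end{equation}
A polynomial $F$ of degree $q$ in Gaussian variables, with values in a Hilbert space, satisfies the hypercontractive bound $\|F\|_{L^4}\leq3^{q/2}\|F\|_{L^2}$. Finally, for an absolute constant $C_0$,
\begin{equation}\label{eq:GUEnorm}
\mathbb P(\|G_n\|_\infty\geq C_0+s)\leq2\exp\big(-cd^n(1+s^2)\big),\qquad s\geq0.
\end{equation}
In particular $\|G_n\|_\infty$ has $L^q$ norm at most $C\sqrt q$, and $\sup_n\|G_n\|_\infty<\infty$ almost surely.

\subsection{Locality and the distribution of the energy}

Let $h:=h_0$ and $\chi:=\|h\|_{(0)}^2$. If $Z$ is a traceless Hermitian one-site observable with $\|Z\|_2=1$, then $\chi\geq|\la Z,h\ra_{(0)}|^2$, and $\la Z,h\ra_{(0)}$ is a non-degenerate Gaussian variable. So $\chi>0$ almost surely. Whenever we fix a realization, we assume $\chi>0$ and $\|\Phi_n\|_\infty\leq CJ_n$.

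For finite $\Delta\subset\Z$, put $H_\Delta:=\sum_{I\subset\Delta}\Phi_I$ and $\Theta^\Delta_t(a):=e^{itH_\Delta}ae^{-itH_\Delta}$. For $\Delta=\Lambda_r$ we write $H_r$ and $\Theta^r$. Let $\Delta(\ell)$ be the $\ell$-neighborhood of $\Delta$. The next two lemmas are versions of well-known facts: the Lieb--Robinson bound \cite{LR72}, and the Gaussian law of the energy \cite{HMH04}. We include proofs of the forms we need.

\begin{lemma}\label{lem:LR}
The limit $\Theta_t=\Theta_t^\Z=\lim_r\Theta^r_t$ exists. Let $a$ be supported on a finite interval $\Delta$, let $\Delta',\Delta''\supset\Delta$ be intervals or $\Z$, and let $\ell\geq1$. With $\eta(\ell):=C\ell^3J_\ell$, we have
\begin{align}
\|\Theta_u^{\Delta'}a-\Theta_u^{\Delta'\cap\Delta(\ell)}a\|_*&\leq\eta(\ell)\|a\|_*&&\text{if }|u|\leq1,\label{eq:LR1}\\
\|\Theta_t^{\Delta'}a-\Theta_t^{\Delta''}a\|_*&\leq2T\eta(\ell)\|a\|_*&&\text{if }|t|\leq T\in\mathbb N\text{ and }\Delta',\Delta''\supset\Delta(T\ell).\label{eq:LR2}
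\end{align}
\end{lemma}

\begin{proof}
For finite $\Delta'$, Duhamel's formula gives
$$\Theta^{\Delta'}_ua=\Theta_u^\Delta a+i\sum_I\int_0^u\Theta^{\Delta'}_s\big([\Phi_I,\Theta^\Delta_{u-s}a]\big)\,ds,$$
where $I\subset\Delta'$ meets $\Delta$ and is not contained in it. There are at most $2n$ such intervals of length $n$. The commutator is supported on the interval $\Delta\cup I$, so we can iterate. We get a series indexed by sequences $(I_1,\dots,I_q)$, whose terms do not depend on $\Delta'$ except through the condition that all the intervals lie in $\Delta'$.

Put $\mu(s):=(s+s_0)^{-3}/J_{s+s_0}$. For large $s_0$, the function $\log\mu$ is non-negative, increasing and concave on $[0,\infty)$. Hence $\mu(s+s')\leq\mu(s)\mu(s')$. The sum of the norms of the terms, weighted by $\mu(|I_1|+\dots+|I_q|)$, is therefore at most
$$\mu(0)\exp\Big(4\sum_nn\|\Phi_n\|_\infty\mu(n)\Big)\|a\|_*\leq C\|a\|_* .$$
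The terms with $|I_1|+\dots+|I_q|\leq\ell$ are the same for $\Delta'$ and for $\Delta'\cap\Delta(\ell)$. This proves the existence of the limit and \eqref{eq:LR1}. Applying \eqref{eq:LR1} in $T$ successive time steps, we approximate both terms in \eqref{eq:LR2} by the same observable.
\end{proof}

\begin{lemma}\label{lem:energy}
Let $\Delta$ be a finite set, $A:=H_\Delta-\tr H_\Delta$ and $\sigma^2:=\tr A^2$. Then $\tr\one_{|A|>s}\leq2e^{-cs^2/|\Delta|}$. If $\Delta$ is a long enough interval, then $c|\Delta|\leq\sigma^2\leq C|\Delta|$ and
$$|\tr e^{iuA}-e^{-\sigma^2u^2/2}|\leq C|u|,\qquad u\in\mathbb R.$$
\end{lemma}

\begin{proof}
Let $A_x$ be the normalized partial trace of $A$ over the sites to the right of $x$. The martingale differences $A_x-A_{x-1}$ involve only terms containing $x$, so they are bounded by $C$. The Golden--Thompson inequality gives $\tr e^{\lambda A_x}\leq e^{C\lambda^2}\tr e^{\lambda A_{x-1}}$ for $x\in\Delta$, and the tail bound follows.

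For an interval, $\|A-\sum_{x\in\Delta}h_x\|_\infty\leq C$, so $\sigma^2/|\Delta|\to\chi$. We may assume that all $\Phi_I$ are traceless. Let $\varphi(u):=\tr e^{iuA}$, and let $V_I$ be the sum of the terms of $A$ meeting $I$. Both $V_I$ and $[A,V_I]$ have norm at most $C|I|$, hence
$$e^{iuA}=e^{iu(A-V_I)}+iuV_Ie^{iuA}+O(u^2|I|^2).$$
The first summand is orthogonal to $\Phi_I$. Deleting the terms which meet $I\cup I'$ shows that
$$|\tr(\Phi_I\Phi_{I'}e^{iuA})-\tr(\Phi_I\Phi_{I'})\varphi(u)|\leq C|u|(|I|+|I'|)\|\Phi_I\|_\infty\|\Phi_{I'}\|_\infty .$$
Thus $\varphi'(u)=i\sum_I\tr(\Phi_Ie^{iuA})=-\sigma^2u\varphi(u)+O(\sigma^2u^2)$. For $u>0$, the error in the statement is then at most $C\int_0^u\sigma^2s^2e^{-\sigma^2(u^2-s^2)/2}ds\leq Cu$. The case $u<0$ follows by conjugation.
\end{proof}

\section{Vanishing of contractions between distinct times}\label{sec:contractions}

Let $T$ be a large integer, and put
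$$L:=T^3,\qquad m:=\lceil\log^2T\rceil,\qquad\kappa:=\lceil\exp((\log\log T)^2)\rceil .$$
Both $m$ and $1/J_m$ are $\kappa^{o(1)}$. A quantity is \emph{negligible} if it is at most $e^{-c\log^2T}$ for large $T$, uniformly in the other parameters. In this section and the next one, $w$ and $n$ are integers with
\begin{equation}\label{eq:wn}
w\geq e^{\sqrt{\log T}},\qquad\kappa^{11}w\leq n\leq\min(w^2,T).
\end{equation}
We write $\omega_{x,y}=\omega^{(n)}_{x,y}$ and $I_x=[x+1,x+n]$. A matrix $G_\ell$, or a term of $H$ of length $\ell$, is \emph{long} if $\ell>w$. Long terms have no deterministic part.

\begin{definition}
A \emph{word} is a product of at most ten factors of the following types:
\begin{enumerate}
\item[(W1)] $e^{iuH_\Delta}$, with $\Delta$ an interval of length at most $2L$;
\item[(W2)] a Weyl string;
\item[(W3)] a translate of a long matrix $G_\ell$;
\item[(W4)] an observable of operator norm at most $1$, supported on a given interval of length at most $w$, which is a measurable function of $G_1,\dots,G_w$.
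\end{enumerate}
All the times, intervals and strings are deterministic. The \emph{duration} of the word is the sum of the numbers $|u|$ in its factors of type (W1).
\end{definition}

\begin{theorem}\label{thm:noreturn}
Let $\kappa^{-4}\leq\tau\leq\kappa^{-1}$ and $\tau\leq|t|\leq T$. Let $O$ be a word of duration at most $\tau^3$, and let $x,y\in\Z$ with $I_y\subset\Lambda_L$. Then $\E\|\omega_{x,y}(Oe^{itH_L})\|_2^2$ is negligible.
\end{theorem}

Theorem~\ref{thm:intro2} is the case $O=1$, $w=\lceil\sqrt n\rceil$. In the proof, the matrix $G_m$ serves as a clock. Its conjugate momentum moves in one direction only. It advances quickly at the start of the evolution, while it is close to zero on the range of $\omega_{x,y}$. The long terms could stop the clock, so we first treat a model in which they are replaced by Weyl strings.

\subsection{A monotone observable}

Let $H'_\Delta$ be $H_\Delta$ with the long terms meeting $I_x\cup I_y$ deleted. \emph{Inserting} a string $P$ in $e^{iuH}$ means replacing it by $e^{i(u-s)H}Pe^{isH}$, for some $s$ between $0$ and $u$.

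\begin{lemma}\label{lem:clock}
Let $\tau,x,y$ be as in Theorem~\ref{thm:noreturn}, and let $\tau\leq t\leq T$. Fix all $G_\ell$ with $\ell\neq m$, and assume that those with $\ell\leq w$ have norm at most $m$. Let $Y$ be obtained from $e^{\mp i(t-\tau)H_L}e^{\mp i\tau H'_L}$ by inserting at most $3m$ given Weyl strings. Let $O'$ be a product of given Weyl strings, of at most ten factors of type \textup{(W4)}, and of exponentials $e^{iuH'_\Delta}$ with $\sum|u|\leq\tau^3$. Then
$$\E_{G_m}\|\omega_{x,y}(O'Y)\|_2^2\leq e^{-\kappa}.$$
\end{lemma}

\begin{proof}
We take the upper signs; for the lower ones, replace $\Pi$ by $-\Pi$ below. We work in the Hilbert space of square integrable functions of $G_m$ with values in $L^2(\A,\tr)$. Its norm, and the norm of operators on it, are written without a subscript. Observables act by left multiplication. Put
$$B:=\kappa^{10},\qquad\lambda:=\tau\kappa^{-1/4},\qquad\Sigma:=B\tau^2\in[\kappa^2,B\kappa^{-2}].$$
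For $1\leq\nu\leq B$, let $y_\nu:=y+2w(\nu-1)$ and $x_\nu:=x+2w(\nu-1)$. The \emph{blocks} $[y_\nu+1,y_\nu+m]$ lie in $I_y$, and an interval of length at most $w$ meets at most one of them. The same holds for the blocks at $x_\nu$ in $I_x$.

There is a subinterval of $[0,\tau]$ of length $\tau/(3m+1)$ with no insertion in its interior. We call it the \emph{gap}. Let $F$ be the ordered product of the strings inserted before the gap. For $0\leq s\leq t$, let $Y_s$ be the part of the product $Y$ up to time $s$, multiplied on the right by $F^*$. Thus the evolution starts from $F^*$, and $Y=Y_tF$. For $s$ in the gap, $Y_s$ is a product of exponentials of Weyl conjugates of $H'_L$, of total time at most $\tau$.

\smallskip\noindent\emph{Step 1: the clock.}
Write $G_m=d^{-m}\sum_\alpha\gamma_\alpha E_\alpha$. The momenta $\pi_\alpha:=i(\partial/\partial\gamma_\alpha-\gamma_\alpha/2)$ are commuting self-adjoint operators with $i[\gamma_\alpha,\pi_\beta]=\delta_{\alpha\beta}$. Let $\Pi:=d^{-m}\sum_\alpha\pi_\alpha E_\alpha$, and let $X_\nu$ be \emph{right} multiplication by $\Pi$, placed on the block at $y_\nu$. The $X_\nu$ commute with each other and with all observables that do not depend on $G_m$. Moreover,
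\begin{equation}\label{eq:comm}
i[G_{m,z},X_\nu]=\omega^{(m)}_{z,y_\nu}\geq0\qquad\text{for every }z\in\Z,
\end{equation}
and this projection commutes with $X_{\nu'}$ for $\nu'\neq\nu$.

Let $\Omega$ be the joint spectral projection of the momenta onto the set $\{\|\Pi\|_\infty\leq C_0,\ |\tr\Pi|\leq d^{-m/2}\}$. We claim that
\begin{equation}\label{eq:cutoff}
\|(1-\Omega)(2+\|\Pi\|_\infty)^BY_s\|\leq e^{-T}.
\end{equation}
Expand $Y_s$ in a Dyson series in the terms containing $G_m$. The term of order $q$ is a polynomial of degree $q$, of norm at most $(CT^5\sqrt q)^q/q!$. The unitary which multiplies the Hermite polynomials of degree $q$ by $i^q$ preserves degrees, and it conjugates $\Pi$ into $G_m/2$. By hypercontractivity, the image of $Y_s$ under this unitary has $L^4$ norm at most $\exp(CT^{10})$. The excluded set has Gaussian measure at most $Ce^{-cd^m}$, by \eqref{eq:GUEnorm} and because $\tr G_m$ has variance $d^{-2m}$. Since $d^m$ exceeds every power of $T$, H\"older's inequality gives \eqref{eq:cutoff}.

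\smallskip\noindent\emph{Step 2: monotonicity.}
Define
$$W:=\prod_{\nu=1}^B(1-\lambda X_\nu),\qquad f(s):=\la Y_s,WY_s\ra,\qquad\xi_s:=W^{1/2}\Omega Y_s .$$
Each factor of $W$ is positive and invertible on the range of $\Omega$, and $f(s)=\|\xi_s\|^2+O(e^{-2T})$. The initial value of $f$ is $\E(1-\lambda\tr G_m/2)^B\leq2$. Insertions do not change $f$, because they commute with $W$. Between insertions we may differentiate, since $Y_s$ is a smooth function of $G_m$ with bounded derivatives.

Put $e_\nu:=\omega^{(m)}_{y_\nu,y_\nu}$. By \eqref{eq:comm}, $f'$ is a sum over $z$ and $\nu$ of terms which are non-positive on the range of $\Omega$. Keeping only $z=y_\nu$ and using \eqref{eq:cutoff}, we obtain
\begin{equation}\label{eq:fprime}
f'(s)\leq-\lambda\eps J_m\sum_\nu\big\la\xi_s,(1-\lambda X_\nu)^{-1/2}e_\nu(1-\lambda X_\nu)^{-1/2}\xi_s\big\ra+e^{-T}.
\end{equation}
In particular $f'\leq e^{-T}$ throughout $[0,t]$.

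\smallskip\noindent\emph{Step 3: decay in the gap.}
The $e_\nu$ are commuting projections. Let $N:=\sum_\nu(1-e_\nu)$. An observable $a$ supported on an interval of length at most $w$ commutes with all but at most one of them, so $\|e^{\pm N}ae^{\mp N}\|\leq e\|a\|_\infty$. Terms which meet no block commute with $N$. If $\|G_m\|_\infty\leq m$, the terms of $H'_\Delta$ which meet a block have total norm at most $CBm^2$. For such $G_m$,
\begin{equation}\label{eq:CT}
\|e^{\pm N}e^{iuH'_\Delta}e^{\mp N}\|\leq e^{CBm^2|u|},
\end{equation}
and the same holds for Weyl conjugates of $H'_\Delta$. The event $\|G_m\|_\infty>m$ has probability at most $e^{-T}$. Since $N$ annihilates the identity matrix, we get $\|e^NY_s\|\leq e^{B/10}$ in the gap.

The operator $N$ commutes with $\Omega$, and $\|e^NW^{1/2}e^{-N}\Omega\|\leq(1+C\lambda)^B$, as is seen block by block. Hence $\|\one_{N>B/2}\,\xi_s\|\leq e^{-B/4}$ in the gap. There, the sum in \eqref{eq:fprime} is at least
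$$\la\xi_s,(B-N-C\lambda B)\xi_s\ra\geq\tfrac14B\|\xi_s\|^2-Be^{-B/2}.$$
Therefore $f'\leq-\frac14\lambda\eps J_mBf+e^{-B/3}$ in the gap. The rate multiplied by the length of the gap equals $\Sigma\kappa^{-1/4-o(1)}$. Together with Step 2, this gives
\begin{equation}\label{eq:fired}
\|\xi_t\|\leq\exp(-\Sigma\kappa^{-1/3}).
\end{equation}

\smallskip\noindent\emph{Step 4: the final projection.}
Move the strings in $O'$ to the left, so that $O'=F'O''$. Here $F'$ is a Weyl string and $O''$ is a product of Weyl conjugates of the other factors. Define commuting projections and their counting operator by
$$e'_\nu(a):=F'^*\,\omega^{(m)}_{x_\nu,y_\nu}(F'aF)\,F^*,\qquad N':=\sum_\nu(1-e'_\nu).$$
The projection $e_\nu'$ involves only left multiplications on the block at $x_\nu$ and right multiplications on the block at $y_\nu$. So the bounds at the start of Step 3 hold for $N'$ too. Comparing $\omega_{x,y}$ with the average over the strings supported on the blocks, we find
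$$\|\omega_{x,y}(O'Y)\|\leq\|e^{-N'}O''Y_t\|\leq e^{10+CBm^2\tau^3}\|e^{-N'}Y_t\|+e^{-T/2}.$$

Averaging $X_\nu$ over the group which defines $e_\nu'$ shows that $e'_\nu X_\nu e'_\nu=(\tr\Pi)e'_\nu$. Let $\zeta$ be a unit vector in the range of $\Omega$, and let $\varsigma:=\|(1-e'_\nu)\zeta\|$. Then
$$\|(1-\lambda X_\nu)^{-1/2}e^{-(1-e'_\nu)}\zeta\|^2\leq1-(1-e^{-2})\varsigma^2+\lambda d^{-m/2}+C\lambda\varsigma+C\lambda^2\leq1+C\lambda^2 .$$
Operators with different indices $\nu$ commute. Taking adjoints and multiplying, we get $\|e^{-N'}Y_t\|\leq e^{C\lambda^2B}\|\xi_t\|+e^{-T}$. Finally, $Bm^2\tau^3\leq\Sigma m^2/\kappa$ and $\lambda^2B=\Sigma\kappa^{-1/2}$ are both $o(\Sigma\kappa^{-1/3})$. The lemma follows from \eqref{eq:fired} and $\Sigma\geq\kappa^2$.
\end{proof}

\subsection{Integrating out the long terms}

\begin{proof}[Proof of Theorem~\ref{thm:noreturn}]
Let $\mathcal G$ be the event that $\|G_\ell\|_\infty\leq m$ for all $\ell\leq w$ with $\ell\neq m$. Its complement has negligible probability, and $\|O\|_\infty$ has bounded moments. It is thus enough to bound
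\begin{equation}\label{eq:braket}
\E\,\one_{\mathcal G}\,\big\la Oe^{itH_L},\,\omega_{x,y}(Oe^{itH_L})\big\ra .
\end{equation}

In the second argument, split off from $e^{itH_L}$ a right factor of duration $\tau$. Expand this factor and the exponentials in $O$ in one Dyson series in the long terms meeting $I_x\cup I_y$, and keep the orders less than $m$. These terms have total norm at most
$$V:=\sum_{\ell>w}2(n+\ell)\,\eps J_\ell\|G_\ell\|_\infty .$$
Since $n\leq w^2$, the $L^q$ norm of $V$ is at most $C\sqrt q$. The total time is at most $1$, so the remainder is bounded by $V^m/m!$ times the norms of the factors of type (W3). Its contribution to \eqref{eq:braket} is negligible.

Each remaining term contains at most $m+10$ explicit long matrices in the second argument. Remove them one at a time with \eqref{eq:ibp}. Each step replaces one of them by a Weyl string, and then does one of two things, in either argument. It replaces another explicit long matrix by a Weyl string, or it inserts a Weyl string in an exponential. The derivatives do not act on $\one_{\mathcal G}$ or on the factors of type (W4). The strings are averaged, and the sums over positions and the integrals over times have total mass at most $T^C$ per step.

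We obtain a combination, of total mass at most $T^{Cm}$, of quantities
$$\E\,\one_{\mathcal G}\,\la\tilde O,\omega_{x,y}(O'Y)\ra .$$
Here $\E\|\tilde O\|_2^2\leq C$, while $O'$ and $Y$ are as in Lemma~\ref{lem:clock}, with at most $2(m+10)\leq3m$ insertions. Condition on the matrices $G_\ell$, $\ell\neq m$. By that lemma and the Cauchy--Schwarz inequality, each quantity is at most $Ce^{-\kappa/2}$. The bound $T^{Cm}e^{-\kappa/2}$ is negligible.
\end{proof}

\section{Outgoing and incoming observables}\label{sec:out}

Let $n=2R$ and $y=-R$, so that $I_y=\Lambda_R$. For $b\in\A_R$ and $\rho\geq R$, define
\begin{align}
K^\rho_b(u)&:=\sum_{x:\,I_x\subset\Lambda_\rho}\Av_P\big[\Theta^\rho_{-u}(P_x^*),P_yb\big]\label{eq:K}\\
&\phantom{:}=\sum_{x:\,I_x\subset\Lambda_\rho}\Big(e^{-iuH_\rho}\,\omega_{x,y}(e^{iuH_\rho})\,b-\omega_{y,x}(be^{-iuH_\rho})\,e^{iuH_\rho}\Big).\label{eq:K2}
\end{align}

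\begin{definition}
Let $\theta:=2\kappa^{-4}$. The \emph{outgoing} observable $v_b^+$ and the \emph{incoming} observable $v_b^-$ are
\begin{equation}\label{eq:v}
v_b^\pm:=\frac i{\eps J_n}G_{n,y}\,b+\int_0^{\pm\theta}K_b^L(u)\,du .
\end{equation}
\end{definition}

The large first term cancels in their difference:
\begin{equation}\label{eq:diff}
v_b^+-v_b^-=\int_{-\theta}^\theta K^L_b(u)\,du .
\end{equation}

\begin{proposition}\label{prop:out}
Assume \eqref{eq:wn}. Let $b=e^{isH_{R-1}}g$, where $|s|\leq R^{-1/3}$ and $g\in\A_R$ is of type \textup{(W4)}. Let $O$ be a word of duration at most $\kappa^{-3}$, and let $1\leq t\leq T$. Then $\E|\tr(O\,\Theta^L_{\pm t}v_b^\pm)|$ is negligible.
\end{proposition}

\begin{proof}
We treat the sign $+$; the other one is identical. A negligible quantity stays negligible after multiplication by $T^C/J_n$. Let $\E_n$ be the expectation over $G_n$ alone.

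The observable $b$ does not depend on $G_n$, so
$$\partial_{P^*}\Theta_t^L(P_yb)=i\eps J_n\sum_{x:\,I_x\subset\Lambda_L}\int_0^t\Theta_t^L\big([\Theta^L_{-u}(P_x^*),P_yb]\big)\,du .$$
Applying \eqref{eq:ibp} to the factor $G_{n,y}$ in \eqref{eq:v}, we get
$$\E_n\tr(O\,\Theta_t^Lv_b^+)=\frac i{\eps J_n}\E_n\Av_P\tr\big((\partial_{P^*}O)\,\Theta^L_t(P_yb)\big)-\int_\theta^t\E_n\tr\big(O\,\Theta_t^LK_b^L(u)\big)\,du .$$

The observable $b$ is a word of duration at most $\kappa^{-12}$. By \eqref{eq:K2} and Theorem~\ref{thm:noreturn} with $\tau=\kappa^{-4}$, the last integral is negligible in $L^1$. The derivative $\partial_{P^*}O$ is a combination, of total mass at most $T^C$, of products $O_1P_x^*O_2$. Here $O_1,O_2$ are words of duration at most $\kappa^{-3}$ which do not depend on $P$. For each of them,
$$\Av_P\tr\big(O_1P_x^*O_2\,\Theta^L_t(P_yb)\big)=\tr\big(O_1\,\omega_{x,y}(O_2e^{itH_L})\,b\,e^{-itH_L}\big).$$
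This is negligible in $L^1$ by Theorem~\ref{thm:noreturn} with $\tau=\kappa^{-1}$.

It remains to bound the fluctuations in $G_n$. The derivative of $\tr(O\,\Theta^L_tv_b^+)$ in the direction $E_\alpha$ is a combination, of total mass at most $T^C/J_n$, of terms $\tr(E_{\alpha,x}\tilde O)$. The observables $\tilde O$ do not depend on $\alpha$ and satisfy $\E\|\tilde O\|_2^2\leq C$. By Bessel's inequality, $\sum_\alpha|\tr(E_{\alpha,x}\tilde O)|^2\leq\|\tilde O\|_2^2$. So \eqref{eq:poincare} bounds the expected conditional variance by $d^{-2n}T^C/J_n^2$, which is negligible.
\end{proof}

\section{Decomposition of neutral observables}\label{sec:decomp}

\subsection{Neutral observables}

We now determine which observables can be written in terms of the differences \eqref{eq:diff}. The condition is that they are almost orthogonal to the functions of the energy, for some choice of boundary conditions.

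\begin{definition}
A random observable $a$ is \emph{regular} if there are $a^{(r)}\in\A_r$, measurable with respect to $G_1,\dots,G_{2r}$, such that almost surely $\|a-a^{(r)}\|_\infty\leq Cr^CJ_{r/4}$ for all large integers $r$. It is \emph{neutral} if, in addition, almost surely there are Hermitian observables $D_R$, supported on $\Lambda_R\setminus\Lambda_{R/2}$, with $\sup_R\|D_R\|_\infty<\infty$ and
$$\sup_{|s|\leq1}\big|\tr\big(a\,e^{is(H_R+D_R)}\big)\big|\leq CR^CJ_{R/4}\qquad\text{for all large }R.$$
\end{definition}

Neutral observables are traceless. Deterministic local observables and $h$ are regular.

\begin{example}\label{ex:neutral}
\begin{enumerate}
\item The \emph{energy current} $\cur:=i\sum_{x\leq0<z}[h_x,h_z]$ satisfies the continuity equation
\begin{equation}\label{eq:cont}
\frac d{dt}\Theta_th=\Theta_t(\sh_{-1}\cur-\cur).
\end{equation}
Define $h_x^{(r)}$ and $\cur^{(r)}$ by keeping only the intervals contained in $\Lambda_r$. Each commutator omitted from $\cur$ involves an interval of length at least $r/2$, so $\cur$ is regular. Since $\cur^{(R)}=i[H_R,\sum_{z>0}h_z^{(R)}]$, the current is neutral, with $D_R=0$.
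\item If $a$ is regular, then its \emph{gradient} $\sh_1a-a$ is neutral. Close $\Lambda_R$ into a cycle, and let $H^{\rm per}$ be the sum of all cyclic translates of the $\Phi_\ell$ with $\ell\leq R/2$. Let $D_R$ be the sum of the terms which wrap around. Then $\|H_R+D_R-H^{\rm per}\|_\infty\leq CR^2J_{R/2}$. By cyclic invariance, $\sh_1a^{(R-1)}-a^{(R-1)}$ is orthogonal to all functions of $H^{\rm per}$.
\end{enumerate}
\end{example}

\subsection{Approximation at a single scale}

In this subsection the realization is fixed, $R$ is large, $n=2R$, $y=-R$, and $g\in\A_r$ with $1\leq r\leq R/2$. The first lemma shows that, in \eqref{eq:K2}, only the term $x=y$ and very short times matter.

\begin{lemma}\label{lem:short}
There is $c_0>0$ with the following property. Let $|s|\leq R^{-2/5}$, $|u|\leq c_0$ and $I_x\subset\Lambda_{20R}$. If $x\neq y$ or $|u|\geq R^{-1/3}$, then
$$\|\omega_{y,x}(e^{isH_{R-1}}g\,e^{-iuH_{20R}})\|_*\leq R^{-10}\|g\|_*,\qquad\|\omega_{x,y}(e^{iuH_{20R}})\|_\infty\leq R^{-10}.$$
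\end{lemma}

\begin{proof}
The second bound follows from the first one, with $s=0$ and $g=1$, by taking adjoints. Put $V:=e^{isH_{R-1}}$ and $U:=e^{iuH_{20R}}$.

Choose greedily $\lceil\log^2R\rceil$ intervals $Z_\nu\subset[2,n-1]$, of length $1$ if $x\neq y$ and of length $\lceil R^{3/4}\rceil$ if $x=y$. We require that the sets $(x+Z_\nu)\cup(y+Z_\nu)$ are at mutual distances greater than $2\sqrt R$, and that each $y+Z_\nu$ is at distance greater than $\sqrt R$ from $\Lambda_r$. It suffices to bound the average, over independent strings $P^\nu$ supported on $Z_\nu$, of
$$\prod_\nu P_y^{\nu*}\cdot VgU^*\cdot\prod_\nu P_x^\nu=V\prod_\nu(V^*P_y^{\nu*}V)\;g\;\prod_\nu(U^*P_x^\nu U)\;U^* .$$
By \eqref{eq:LR1}, the factors can be reordered with a total error of at most $C\eta(\sqrt R)\log^2R\,\|g\|_*$. Up to this error, the average equals
$$Vg\prod_\nu M_\nu\,U^*,\qquad M_\nu:=V^*\big(\Av_{P^\nu}P_y^{\nu*}\,VU^*\,P^\nu_x\big)U .$$
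It remains to show that $\|M_\nu\|_\infty\leq3/4$.

If $x\neq y$, then $\Av P^{\nu*}_yP^\nu_x$ is $1/d$ times the flip of two sites. So $\|M_\nu\|_\infty\leq1/2+C(|u|+|s|)$. If $x=y$, then $\|M_\nu\|_\infty$ is the norm of the partial trace of $VU^*$ over $Z:=y+Z_\nu$. Delete the terms crossing the boundary of $Z$, which have bounded total norm, and apply Lemma~\ref{lem:energy}:
$$\|M_\nu\|_\infty\leq|\tr e^{i(s-u)H_Z}|+C(|u|+|s|)\leq\exp(-cR^{1/12})+C(|u|+|s|).$$
Both bounds are at most $3/4$ for small $c_0$ and large $R$.
\end{proof}

\begin{proposition}\label{prop:step}
Let $D_R$ be Hermitian with $\|D_R\|_\infty\leq C$, and let $R^{-1/3}\leq\theta\leq c_0$. There is a function $\beta$, determined by $H_{R-1}$, supported on $|s|\leq R^{-2/5}$, with $\|\beta\|_{L^1}\leq R$ and $\|\beta\|_{L^\infty}\leq R^2$, such that
\begin{equation}\label{eq:b}
b:=\int\beta(s)\,e^{isH_{R-1}}g\,ds
\end{equation}
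satisfies
$$\Big\|g-\int_{-\theta}^\theta K_b^{20R}(u)\,du\Big\|_2\leq R^{-c}\|g\|_2+Ce^{-cR/r}\|g\|_\infty+R\sup_{|s|\leq2R^{-1/3}}\big|\tr\big(g\,e^{is(H_R+D_R)}\big)\big| .$$
\end{proposition}

\begin{proof}
We first construct an approximate inverse of the Gaussian density. Let $\delta:=1/100$ and $\varrho:=\sqrt{\delta\log R}$. Let $0\leq\zeta\leq1$ be smooth, equal to $1$ on $[-1,1]$ and supported on $[-2,2]$. Write
$$\zeta(z/\varrho)\,e^{z^2/2}=\int\hat\psi(\lambda)e^{i\lambda z}d\lambda,\qquad\psi(z):=\int_{|\lambda|\leq R^{2\delta}}\hat\psi(\lambda)e^{i\lambda z}d\lambda,\qquad\phi(z):=e^{-z^2/2}\psi(z).$$
Three integrations by parts give $|\hat\psi(\lambda)|\leq CR^{3\delta}(1+|\lambda|)^{-3}$. Hence
\begin{equation}\label{eq:phi}
\sup_z|\phi(z)-\zeta(z/\varrho)|\leq CR^{-\delta},\qquad\int|\lambda|\,|\hat\phi(\lambda)|\,d\lambda\leq CR^{3\delta}.
\end{equation}
Let $A:=H_{R-1}-\tr H_{R-1}$, $\sigma^2:=\tr A^2$, and $b:=(2\pi)^{-1/2}\sigma\,\psi(A/\sigma)\,g$. Since $\sigma^2$ is of order $R$, this has the form \eqref{eq:b} with the stated bounds. More precisely, $\|\beta\|_{L^1}\leq CR^{1/2+3\delta}$.

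By Lemma~\ref{lem:short}, we may keep only $x=y$ and $|u|\leq R^{-1/3}$, with an error of at most $CR^{-8}\|g\|_2$. The terms containing an endpoint of $\Lambda_R$ have bounded total norm. Hence $\Theta^{20R}_{-u}(P_y^*)=e^{-iuA}P_y^*e^{iuA}+O(|u|)$ in operator norm. After this replacement, the integrand becomes
$$\tr(e^{iuA})\,e^{-iuA}b-\tr(be^{-iuA})\,e^{iuA}.$$
In the first term, replace $\tr e^{iuA}$ by $e^{-\sigma^2u^2/2}$, using Lemma~\ref{lem:energy}. In the second term, substitute \eqref{eq:b} and replace $e^{i(s-u)H_{R-1}}$ by $e^{i(s-u)(H_R+D_R)}$. After integration in $u$, each of these three replacements costs at most
$$CR^{-2/3}\|\beta\|_{L^1}\|g\|_2\leq CR^{-1/6+3\delta}\|g\|_2 .$$
The second term is now bounded by the supremum in the statement. In the first term we extend the integral to $u\in\mathbb R$, with an error of at most $e^{-cR^{1/3}}\|g\|_2$. It then equals $\phi(A/\sigma)g$.

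Let $A_{\rm in}$ and $A_{\rm out}$ be the centered Hamiltonians of $\Lambda_r$ and $\Lambda_{R-1}\setminus\Lambda_r$. They commute, and $\|A-A_{\rm in}-A_{\rm out}\|_\infty\leq C$. By \eqref{eq:phi}, replacing $A$ by $A_{\rm in}+A_{\rm out}$ changes $\phi(A/\sigma)$ by at most $CR^{3\delta-1/2}$ in norm. Therefore
$$\|g-\phi(A/\sigma)g\|_2\leq CR^{-\delta}\|g\|_2+\|\one_{|A_{\rm in}|>\sigma}\,g\|_2+\|\one_{|A_{\rm out}|>(\varrho-1)\sigma}\,g\|_2 .$$
By Lemma~\ref{lem:energy}, the middle term is at most $Ce^{-cR/r}\|g\|_\infty$. The last norm factorizes, because the two supports are disjoint, and so it is at most $CR^{-c}\|g\|_2$.
\end{proof}

\subsection{Iteration over scales}

\begin{theorem}\label{thm:decomp}
Let $a$ be neutral. Almost surely, for every large enough power of two $T$, one can write
$$a=\sum_{0\leq p<p_*}(a_p^+-a_p^-)+z,\qquad p_*\leq\log T,$$
with traceless $a_p^\pm\in\A_T$, in such a way that for all $k\in[-\pi,\pi]$,
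\begin{gather}
\|a_p^\pm\|_{(k)}\leq\exp\big(2(\log T)^{3/4}\big),\qquad\|z\|_{(k)}\leq T^{-20},\label{eq:sizes}\\
\int_1^T\Big(|\la a_p^\pm,\Theta_{\pm t}a_p^\pm\ra_{(k)}|+|\la h,\Theta_{\pm t}a_p^\pm\ra_{(k)}|\Big)\,dt\leq T^{-20}.\label{eq:outgoing}
\end{gather}
\end{theorem}

\begin{proof}
\emph{Step 1: construction.}
Define scales by
$$r_0:=\lceil e^{\sqrt{\log T}}\rceil,\qquad R_p:=\kappa^{11}r_p,\qquad r_{p+1}:=20R_p .$$
Let $p_*$ be the first index with $J_{r_{p_*}}\leq T^{-100}$, and let $r_*:=r_{p_*}$. Then $p_*\leq\log r_*\leq C(\log T)^{2/3}$. For $p<p_*$, the pair $w=2r_p$, $n=2R_p$ satisfies \eqref{eq:wn}. The couplings vary slowly from one scale to the next:
\begin{equation}\label{eq:slow}
\log\big(J_{r_p/4}/J_{r_{p+1}}\big)\leq\tfrac32\sqrt{\log r_{p+1}}\,\log(80\kappa^{11})=o(\log r_p).
\end{equation}

Define recursively, for $0\leq p\leq p_*$,
\begin{equation}\label{eq:gp}
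g_p:=a^{(r_p)}-\sum_{q<p}\int_{-\theta}^\theta K_q^{r_p}(u)\,du .
\end{equation}
Here $b_q$ is given by \eqref{eq:b} with $g=g_q$ and $R=R_q$. The observables $K_q^\rho$ and $v_q^\pm$ are given by \eqref{eq:K} and \eqref{eq:v} with $b=b_q$ and $R=R_q$. By induction, $g_p\in\A_{r_p}$, and $g_p$ is a function of $G_1,\dots,G_{2r_p}$. So after normalization it is of type (W4) for $w=2r_p$.

We have $\|g_p\|_\infty\leq r_*^C(1+\max_{q<p}\|g_q\|_\infty)$, which gives $\|g_p\|_\infty\leq\exp(C(\log T)^{4/3})$. A negligible quantity stays negligible after multiplication by this bound.

\smallskip\noindent\emph{Step 2: the probabilistic input.}
Almost surely, for all large powers of two $T$ and all $p<p_*$, the following quantities are negligible:
\begin{gather}
\sum_{|x|\leq T}\int_{\theta/2\leq|u|\leq1}\|\omega^{(2R_p)}_{x,-R_p}(e^{iuH_L})\|_2\,du,\label{eq:good1}\\
\sum_{|x|\leq T^2}\int_1^T|\la\sh_xO,\Theta^L_{\pm t}v_p^\pm\ra|\,dt,\qquad O\in\{1,\,h,\,v_p^\pm\}.\label{eq:good2}
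\end{gather}
Indeed, $h$ and $v_p^\pm$ are combinations of words with at most six factors and of duration at most $2\theta+R_p^{-2/5}\leq\kappa^{-3}$. Translates and adjoints of words are words. The random scalar coefficients in these combinations are $\|g_p\|_\infty$, the values of $\beta$, and the norms and traces of the $\Phi_\ell$. Replace them by their upper bounds. What remains are deterministic positive combinations of the quantities in Theorem~\ref{thm:noreturn} and Proposition~\ref{prop:out}, and these have negligible expectation. Markov's inequality and the Borel--Cantelli lemma prove the claim. From now on the realization is fixed.

\smallskip\noindent\emph{Step 3: localization.}
Let $q<p$, $\rho\geq r_p$ and $|u|\leq1$. Consider the sum \eqref{eq:K} which defines $K_q^\rho(u)$. An interval $I_x$ not contained in $\Lambda_{r_p/2}$ is at a distance $\ell>r_p/4$ from $\Lambda_{R_q}$. There are at most two such intervals for each $\ell$, and by \eqref{eq:LR1} each contributes at most $C\eta(\ell-1)\|b_q\|_2$. For $I_x\subset\Lambda_{r_p/2}$, the observable $\Theta^\rho_{-u}(P_x^*)$ is independent of $\rho$ up to an error $C\eta(r_p/4)$. Since $\|b_q\|_2\leq R_q\|g_q\|_2$, we conclude that
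\begin{equation}\label{eq:tail}
\|K_q^\rho(u)-K_q^{r_p}(u)\|_2\leq r_*^CJ_{r_p/4}\|g_q\|_2 .
\end{equation}

\smallskip\noindent\emph{Step 4: the remainders are nearly neutral.}
Let $p<p_*$, let $\tilde H:=H_{R_p}+D_{R_p}$, and let $\tilde\Theta$ be its evolution. We claim that
\begin{equation}\label{eq:neutralgp}
\sup_{|s|\leq\theta/2}|\tr(g_pe^{is\tilde H})|\leq\mathcal E_p:=r_*^CJ_{r_p/4}\Big(1+\sum_{q<p}\|g_q\|_2\Big).
\end{equation}
The term $a^{(r_p)}$ in \eqref{eq:gp} satisfies this bound because $a$ is neutral. Consider the term of index $q$. As in Step 3, we may keep only the intervals $I_x\subset\Lambda_{r_p/2}$. The observable $D_{R_p}$ is supported outside $\Lambda_{r_p}$. So by Duhamel's formula and \eqref{eq:LR1}, the evolutions of $P_x^*$ under $\Theta^{r_p}$, $\Theta^L$ and $\tilde\Theta$ agree up to $C\eta(r_p/4)$ for $|u|\leq1$. Set
$$F_x(u):=\Av_P\tr\big(e^{is\tilde H}\,\tilde\Theta_{-u}(P_x^*)\,P_yb_q\big).$$
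By cyclicity of the trace,
$$\Av_P\tr\big(e^{is\tilde H}\,[\tilde\Theta_{-u}(P_x^*),P_yb_q]\big)=F_x(u)-F_x(u+s).$$
The integral of this difference over $[-\theta,\theta]$ involves only the values of $F_x$ on $\theta/2\leq|u|\leq3\theta/2$. There,
$$|F_x(u)|\leq\big(\|\omega_{x,y}(e^{iuH_L})\|_2+C\eta(r_p/4)\big)\|b_q\|_2 .$$
Now \eqref{eq:neutralgp} follows from \eqref{eq:good1}, since negligible quantities are smaller than $J_{r_p/4}\geq T^{-100}$.

\smallskip\noindent\emph{Step 5: the remainders decay.}
By \eqref{eq:gp},
$$g_{p+1}=\Big(g_p-\int_{-\theta}^\theta K_p^{r_{p+1}}du\Big)+\big(a^{(r_{p+1})}-a^{(r_p)}\big)-\sum_{q<p}\int_{-\theta}^\theta\big(K_q^{r_{p+1}}-K_q^{r_p}\big)du .$$
Apply Proposition~\ref{prop:step} to the first bracket. We have $2R_p^{-1/3}\leq\theta/2$, and $e^{-cR_p/r_p}\|g_p\|_\infty$ is negligible. With \eqref{eq:tail} and \eqref{eq:neutralgp}, and after increasing the constant in $\mathcal E_p$, this gives
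$$\|g_{p+1}\|_2\leq r_p^{-c}\|g_p\|_2+\mathcal E_p .$$
By \eqref{eq:slow}, it follows that
$$\frac{\|g_{p+1}\|_2}{J_{r_{p+1}}}\leq\frac12\,\frac{\|g_p\|_2}{J_{r_p}}+r_*^C\Big(1+\sum_{q<p}\|g_q\|_2\Big).$$
The number $1/J_{r_0}=\exp((1+o(1))(\log T)^{3/4})$ exceeds every power of $r_*$. Induction on $p$ therefore yields
\begin{equation}\label{eq:decay}
\|g_p\|_2\leq(1+\|g_0\|_2)\,J_{r_p}/J_{r_0},\qquad0\leq p\leq p_* .
\end{equation}

\smallskip\noindent\emph{Step 6: conclusion.}
Define $a_p^\pm\in\A_{r_*}$ by replacing $K_p^L$ with $K_p^{r_*}$ in the definition of $v_p^\pm$, and subtracting the trace. This trace equals $\tr v_p^+=\tr v_p^-$, and it is negligible by \eqref{eq:good2} with $O=1$. The decomposition holds with $z:=g_{p_*}+a-a^{(r_*)}$, which is traceless. By \eqref{eq:slow}, \eqref{eq:tail} and \eqref{eq:decay},
$$\|a_p^\pm\|_2\leq r_*^C/J_{r_0},\qquad\|a_p^\pm-v_p^\pm\|_2\leq T^{-90},\qquad\|g_{p_*}\|_2\leq T^{-90}.$$
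Then \eqref{eq:sizes} follows from \eqref{eq:knorm}, after writing $a-a^{(r_*)}$ as a telescoping sum of local terms.

For \eqref{eq:outgoing}, we split the sum over $x$ in $\la\cdot,\cdot\ra_{(k)}$. For $|x|\leq T^2$, replace $\Theta$ by $\Theta^L$ using \eqref{eq:LR2}, replace $a_p^\pm$ by $v_p^\pm$, and apply \eqref{eq:good2}. For $|x|>T^2$, use \eqref{eq:LR2} with $\ell=|x|/(4T)$. It shows that $\Theta_{\pm t}a_p^\pm$ is within $2T\eta(|x|/(4T))\|a_p^\pm\|_2$ of a traceless element of $\A_{|x|/2}$. Since $h$ is almost local, the sum over these $x$ is smaller than every power of $1/T$.
\end{proof}

\section{Diffusive bounds for the energy}\label{sec:diffusion}

Put $Q_t:=\int_0^t\Theta_s(\cur)\,ds$. The forms $\la\cdot,\cdot\ra_{(k)}$ are invariant under $\Theta$, so \eqref{eq:knorm} and \eqref{eq:cont} give
\begin{equation}\label{eq:SQ}
2\big(S(k,0)-S(k,t)\big)=\|\Theta_th-h\|_{(k)}^2=|1-e^{ik}|^2\,\|Q_t\|_{(k)}^2 .
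\end{equation}
Dividing by $k^2$ and letting $k\to0$, we obtain the Green--Kubo identity
\begin{equation}\label{eq:GK}
\sum_xx^2\big(\Cc(x,t)-\Cc(x,0)\big)=\|Q_t\|_{(0)}^2=\int_{-t}^t(t-|s|)\sum_x\tr\big(\cur\,\Theta_s(\sh_x\cur)\big)\,ds .
\end{equation}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
By Example~\ref{ex:neutral}, Theorem~\ref{thm:decomp} holds almost surely for $\cur$, for the gradient of $h$, and for the gradients of all Weyl strings. Given a large $t$, let $T$ be the power of two with $3t\leq T<6t$. Put
$$\Gamma:=\exp\big(3(\log T)^{3/4}\big),\qquad\bar a:=\frac1t\int_0^t\Theta_s(a)\,ds .$$
Note that $C\Gamma^3\leq\Xi(t)$ for large $t$.

\smallskip\noindent\emph{Time averages of neutral observables.}
For $0\leq t'\leq t$, stationarity and \eqref{eq:outgoing} give
$$\Big\|\int_0^{t'}\Theta_sa_p^\pm\,ds\Big\|_{(k)}^2\leq2t'\int_0^{t'}|\la a_p^\pm,\Theta_{\pm s}a_p^\pm\ra_{(k)}|\,ds\leq2t'\big(\|a_p^\pm\|_{(k)}^2+1\big).$$
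With \eqref{eq:sizes}, we get for each of the neutral observables $a$ above
\begin{equation}\label{eq:avg}
\sum_{p,\pm}\|\bar a_p^\pm\|_{(k)}\leq\frac\Gamma{\sqrt t},\qquad\Big\|\int_0^{t'}\Theta_sa\,ds\Big\|_{(k)}\leq\Gamma\sqrt{t'} .
\end{equation}

\smallskip\noindent\emph{Upper bounds.}
For $a=\cur$, this says $\|Q_{t'}\|_{(k)}\leq\Gamma\sqrt{t'}$. By \eqref{eq:SQ} and \eqref{eq:GK}, it proves the upper bound in (1) and the first inequality in (2).

Next let $a$ be $h$ or a traceless Weyl string. Applying \eqref{eq:avg} to its gradient gives
\begin{equation}\label{eq:mode}
\|\bar a\|_{(k)}^2\leq C\min\Big(1,\frac{\Gamma^2}{k^2t}\Big).
\end{equation}
For $a=h$, the left-hand side is the double time average of $S$, so this is the second inequality in (2). Integrating \eqref{eq:mode} over $k$ gives $\|\bar a\|_2^2\leq C\Gamma t^{-1/2}$. By linearity, the upper bound in (3) follows.

\smallskip\noindent\emph{Lower bounds.}
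Use the decomposition of $a=\sh_1h-h$. The number $\la\Theta_{\mp2t}\bar h,\bar a_p^\pm\ra_{(k)}$ is an average of $\la h,\Theta_{\pm s}a_p^\pm\ra_{(k)}$ over $s\in[t,3t]$, with a density bounded by $1$. By \eqref{eq:outgoing} it is at most $T^{-20}$ in modulus. Also $\|\bar h-\Theta_{\mp2t}\bar h\|_{(k)}\leq2\|\Theta_th-h\|_{(k)}$. Therefore
$$|\la\bar h,\bar a_p^\pm\ra_{(k)}|\leq2\|\Theta_th-h\|_{(k)}\,\|\bar a_p^\pm\|_{(k)}+T^{-20}.$$
Sum over $p$ and over the signs, and use \eqref{eq:knorm}, \eqref{eq:SQ} and \eqref{eq:avg}:
\begin{equation}\label{eq:dipole}
|1-e^{ik}|\,\|\bar h\|_{(k)}^2=|\la\bar h,\bar a\ra_{(k)}|\leq\frac{2\Gamma}{\sqrt t}\,|1-e^{ik}|\,\|Q_t\|_{(k)}+T^{-19}.
\end{equation}

Suppose that $k^2t\leq\Gamma^{-3}$. The bound on $Q_{t'}$ gives $\|\bar h-h\|_{(k)}\leq|k|\Gamma\sqrt t\leq\Gamma^{-1/2}$. Since $\|h\|^2_{(k)}\to\chi$ as $k\to0$, we have
\begin{equation}\label{eq:survive}
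\|\bar h\|_{(k)}^2\geq\chi/2 .
\end{equation}
Integrating \eqref{eq:survive} over these $k$ proves the lower bound in (3).

If in addition $|k|\geq T^{-10}$, then \eqref{eq:dipole} and \eqref{eq:survive} give $\|Q_t\|_{(k)}\geq\chi\sqrt t/(8\Gamma)$. By \eqref{eq:LR2}, we have $\sum_x|x|\,|\la Q_t,\sh_xQ_t\ra|\leq CT^6$. So $k\mapsto\|Q_t\|_{(k)}^2$ has Lipschitz constant at most $CT^6$, and the estimate extends to $|k|<T^{-10}$. Thus
$$\|Q_t\|_{(k)}^2\geq c\,t/\Gamma^2\qquad\text{whenever }k^2t\leq\Gamma^{-3}.$$
By \eqref{eq:SQ} and \eqref{eq:GK}, this proves the lower bounds in (2) and (1).
\end{proof}

The factor $\Xi(t)$ has a single source. To control the dynamics up to time $T$, we only use the relaxation produced by terms longer than $r_0$, and their couplings tend to zero as $T\to\infty$.

\begin{question}
Does $t^{-1}\sum_xx^2\Cc(x,t)$ converge almost surely to a finite positive constant? Does Theorem~\ref{thm:main} remain true when only finitely many GUE terms are kept in \eqref{eq:model}, or at finite temperature?
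\end{question}

\end{document}
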